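\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ob}{ob}

\title{A Noether--Lefschetz theorem for surface group representations}
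\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask which representations of a closed surface group into a real semisimple Lie group are the monodromy of a variation of Hodge structure for some complex structure on the surface. We prove that they have measure zero, except for the groups $\PSL(2,\R)$, $\PSL(2,\R)^2$ and $\PU(2,1)$. Our bound on their codimension is sharp for $\PU(n,1)$.

For $\PU(2,1)$ we prove a converse. Every dense representation with positive Toledo invariant admits an equivariant holomorphic immersion into the ball, once an explicit number of trivial handles is added to the surface. Two handles suffice when the Toledo invariant is at most a third of its maximal value. The proof combines the deformation theory of curves with the dynamics of the mapping class group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

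\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$, with fundamental group $\Gamma_g$. Let $G$ be a connected semisimple Lie group with trivial center and no compact factor, and let $Y$ be its symmetric space. We denote by $\X(\Sigma_g,G)$ the manifold of conjugacy classes of Zariski dense representations of $\Gamma_g$ into $G$. Each complex structure on $\Sigma_g$ singles out a subset of $\X(\Sigma_g,G)$, made of the monodromies of polarized variations of Hodge structure. Simpson described this subset in terms of Higgs bundles \cite{Si88,Si92}.

The subset moves with the complex structure. We call a representation \emph{Hodge} if it belongs to it for at least one complex structure. In other words, its non-Abelian Noether--Lefschetz locus in Teichm\"uller space is non-empty \cite{Si97}. The geometry of these loci has been studied intensively in recent years \cite{ET,LL,HSYZ,HZ}. This paper is about the preliminary question: which representations are Hodge?

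\medskip
Realization problems of this kind were solved by Haupt for periods of Abelian differentials \cite{Haupt}, and by Gallo, Kapovich and Marden for projective structures \cite{GKM}. For $G=\PSL(2,\R)$, the Hodge representations are the holonomies of branched hyperbolic structures. They form an open set, and the problem of recognizing them goes back to Tan and Goldman \cite{Tan,Go06}; see also \cite{Mathews}. For $\PU(2,1)$, Loftin and McIntosh described the corresponding Higgs bundles on a given Riemann surface \cite{LM}. Beyond $\PSL(2,\R)$, we know of no earlier result that decides whether a general representation of $\Gamma_g$ can be Hodge.

Our first theorem settles this question for all groups. As in the classical Noether--Lefschetz theorem, the answer is negative apart from a short list of exceptions.

\begin{mainthm}\label{t:NL}
The set of Hodge representations has positive measure in $\X(\Sigma_g,G)$ if and only if one of the following holds:
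\begin{itemize}
\item $G=\PSL(2,\R)$ or $G=\PU(2,1)$,
\item $G=\PSL(2,\R)\times\PSL(2,\R)$ and $g\geq 3$.
\end{itemize}
In these cases it has non-empty interior.
\end{mainthm}

\begin{rmk}
It matters that the surface is closed. On punctured spheres, there are open sets of representations into every $\mathrm{SU}(p,q)$ that are Hodge for all complex structures \cite{DT,TT}.
\end{rmk}

We will say that a subset of a manifold has \emph{codimension at least $c$} if it is covered by countably many submanifolds of codimension at least $c$. It has \emph{codimension $c$} if it also contains a submanifold of codimension $c$. When $Y$ has a $G$-invariant complex structure, the \emph{degree} of a representation is the degree of the pull-back of the canonical bundle of $Y$ by any smooth equivariant map. This integer is a multiple of the Toledo invariant.

\begin{mainthm}\label{t:codim}
The following holds in $\X(\Sigma_g,G)$.
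\begin{itemize}
\item[$(i)$] Outside a set of codimension at least $2g$, every Hodge representation admits an equivariant map $\widetilde\Sigma_g\to Y$ that is holomorphic for some complex structure on $\Sigma_g$ and some invariant complex structure on $Y$.
\item[$(ii)$] Let $Y$ have an invariant complex structure, of dimension $n$. The representations of degree $d$ that admit such a map form a set of codimension at least
\[2\max\big(0,\ (n-3)(g-1)+d\big)~,\]
which is empty unless $d>0$.
\item[$(iii)$] This is the exact codimension when $G=\PU(n,1)$, $n\geq 2$ and $0<d<(n+1)(g-1)$.
\end{itemize}
\end{mainthm}

The only simple group other than $\PSL(2,\R)$ in Theorem~\ref{t:NL} is $\PU(2,1)$. Its symmetric space is the ball $\B^2$, and the degree ranges over the integers with $|d|\leq 3g-3$. For this group we obtain an existence theorem whose hypotheses involve the representation alone. Here \emph{dense} refers to the Lie group topology.

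\begin{mainthm}\label{t:handles}
Let $\rho:\Gamma_g\to\PU(2,1)$ have dense image and degree $d>0$. Let
\[g'\geq\max(g,\ d+1)+2~,\]
and let $p:\Sigma_{g'}\to\Sigma_g$ collapse $g'-g$ handles. Then, for some complex structure on $\Sigma_{g'}$, there is a holomorphic immersion $\widetilde\Sigma_{g'}\to\B^2$ which is equivariant under $\rho\circ p_*$.
\end{mainthm}

In particular, two handles suffice when $0<d\leq g-1$. Negative degrees are reduced to positive ones by complex conjugation. As a consequence, we determine which integral homology classes of a finitely generated dense subgroup of $\PU(2,1)$ are represented by holomorphic curves: the only condition is the positivity of the degree (Corollary~\ref{c:homology}).

\begin{rmk}
We do not obtain a criterion for an individual representation to be Hodge without added handles. We also do not know whether adding handles can make a general representation Hodge when $G$ is not in the list of Theorem~\ref{t:NL}.
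\end{rmk}

The bounds in Theorem~\ref{t:codim} come from the Hodge structure on the tangent space of the character variety. Related first order obstructions are used in \cite{LL}, where the representation is fixed and the curve moves. For Theorem~\ref{t:handles}, we follow the strategy of Kapovich's proof of Haupt's theorem \cite{Kap}: the representations that we can realize form an open set invariant under the mapping class group, so it is enough to control orbit closures. We do this with twist flows, as in \cite{GX}, and by sliding a superfluous handle, as in \cite{DuT,GM}.

\subsection*{Structure of the article}
Section~\ref{s:background} collects the facts that we need on character varieties and variations of Hodge structure. In Section~\ref{s:handles}, we show that a dense representation with one trivial handle lies in the interior of its orbit closure. Section~\ref{s:size} proves Theorems~\ref{t:NL} and~\ref{t:codim}, and Section~\ref{s:curves} proves Theorem~\ref{t:handles}. Section~\ref{s:more} gives two complements.

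\section{Character varieties and variations of Hodge structure}\label{s:background}

\subsection{Character varieties}\label{ss:char}
Let $\g$ be the Lie algebra of $G$ and $\langle\cdot,\cdot\rangle$ its Killing form. The space $\X(\Sigma_g,G)$ is a real analytic manifold. Its tangent space at $\rho$ is $H^1(\Sigma_g,\g_\rho)$, where $\g_\rho$ is the adjoint local system, and the cup product makes it a symplectic vector space \cite{Go84}. The word \emph{orbit} will always refer to the action of the mapping class group on $\X(\Sigma_g,G)$.

Let $c$ be a simple closed curve and let $z\in G$ commute with $\rho(c)$. Cutting the flat bundle along $c$ and regluing it by $z$ gives a new representation, the \emph{twist} of $\rho$ along $c$ by $z$. The twists by the powers of $\rho(c)$ are the images of $\rho$ under the powers of the Dehn twist. If $\Ad\rho(c)$ fixes $\zeta\in\g$, the derivative at $t=0$ of the twist by $\exp(t\zeta)$ is the symplectic dual of the linear form
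\begin{equation}\label{e:twist}
[u]\longmapsto\pm\langle u(c),\zeta\rangle~,
\end{equation}
where $u:\Gamma_g\to\g$ is a cocycle \cite{Go86}.

We will use the classification of components for $\PU(2,1)$.

\begin{theo}[Xia \cite{Xia}]\label{t:Xia}
Two representations of $\Gamma_g$ into $\PU(2,1)$ with the same degree lie in the same connected component of $\Hom(\Gamma_g,\PU(2,1))$.
\end{theo}

Xia states this for conjugacy classes of reductive representations. The form above follows because $\PU(2,1)$ is connected and the closure of every conjugacy class contains a reductive representation.

\subsection{Variations of Hodge structure}\label{ss:vhs}
A \emph{Hodge structure} on $\g$ is a Lie algebra grading $\g_\C=\bigoplus_{p\in\Z}\g^p$ such that $\overline{\g^p}=\g^{-p}$ and such that $(-1)^p$ is a Cartan involution of $\g$. It is determined by the filtration $F^p=\bigoplus_{q\geq p}\g^q$. Its \emph{depth} is the largest $m$ with $\g^m\neq0$. Since $G$ is not compact, $m\geq1$.

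Hodge structures fall into countably many $G$-conjugacy classes. Each class $D$ is an open subset of a flag variety $\check D$ of the complexified group $G_\C$. The tangent space of $D$ is $\g_\C/F^0$, and the subspace $F^{-1}/F^0$ is called \emph{horizontal}. The classes of depth $1$ are the space $Y$ with its invariant complex structures, if it has any. For these, every tangent vector is horizontal.

\begin{defi}
A representation $\rho\in\X(\Sigma_g,G)$ is \emph{Hodge} if there exist a Riemann surface structure $X$ on $\Sigma_g$, a class $D$, and a $\rho$-equivariant horizontal holomorphic map $f:\widetilde X\to D$.
\end{defi}

This is the usual description of a polarized variation of Hodge structure by its period map; see \cite[\S4]{Si92}. Fix such a triple $(X,\rho,f)$, of depth $m$. The flat bundle $E=\g_\rho\otimes\C$ has a smooth grading $\bigoplus E^p$ and a holomorphic filtration $F^p$. We give $E^p$ the holomorphic structure of $F^p/F^{p+1}$. The differential of $f$ is a holomorphic map
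\[\theta:T_X\longrightarrow E^{-1}~.\]
If $\alpha$ is a form with values in $E$, we write $\alpha_p$ for its component in $E^p$.

By a theorem of Deligne \cite[\S2]{Zucker}, $H^1(\Sigma_g,\g_\rho)$ carries a real Hodge structure $\bigoplus H^{p,1-p}$ of weight $1$. The summand with the lowest index is $H^{-m,m+1}\cong H^1(X,E^{-m})$, and the projection onto it is given on closed forms by
\[\ob:H^1(\Sigma_g,\g_\rho)\longrightarrow H^1(X,E^{-m})~,\qquad[\alpha]\longmapsto[\alpha_{-m}^{0,1}]~.\]

\begin{lem}\label{l:ob}
The $\R$-linear map $\ob$ is surjective, and $\deg E^{-m}<0$.
\end{lem}

\begin{proof}
If $z\in H^{-m,m+1}$, then $\bar z$ lies in the different summand $H^{m+1,-m}$. Hence the real class $z+\bar z$ projects to $z$.

The Killing form identifies $E^{-m}$ with the dual of $F^m$. By Griffiths' curvature formula \cite{Gr}, we have $\deg F^m\geq0$, with equality only if $F^m$ is a flat subbundle. As $\rho$ is Zariski dense, the fiber of a flat subbundle is an ideal of $\g_\C$. But $\g^m$ is Abelian and non-zero, so it is not an ideal.
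\end{proof}

\subsection{Holomorphic curves in the ball}
We will produce examples with the following case of Simpson's existence theorem for systems of Hodge bundles. For $n=2$, see also \cite[\S5]{LM}. Recall that the \emph{slope} of a bundle is its degree divided by its rank.

\begin{theo}[Simpson {\cite[Theorem 1 and \S8]{Si88}}]\label{t:Simpson}
Let $W$ be a holomorphic bundle of rank $n$ on $X$, and let $\theta:T_X\to W$ be non-zero. Consider the subbundles of $\OO\oplus W$ of the form $W'$ with $0\neq W'\subset W$, or of the form $\OO\oplus W'$ with $\theta(T_X)\subset W'\subsetneq W$. Assume that they all have smaller slope than $\OO\oplus W$.

Then there are an irreducible representation $\rho:\Gamma_g\to\PU(n,1)$ and a $\rho$-equivariant holomorphic map $f:\widetilde X\to\B^n$ such that $f^*T_{\B^n}=W$ and $df=\theta$.
\end{theo}

An irreducible subgroup of $\PU(n,1)$ is Zariski dense or preserves a totally real, totally geodesic subspace of $\B^n$ \cite{CG}. In the second case the degree vanishes. The representation in Theorem~\ref{t:Simpson} has degree $-\deg W>0$, so it is Zariski dense.

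\section{Handles and mapping class group orbits}\label{s:handles}

In this section, $G$ is simple and has a compact Cartan subgroup $T$. This holds for every simple group of Hermitian type, and it implies that $\g_\C$ is simple. An element of $G$ is \emph{regular elliptic} if it is conjugate to a regular element of $T$. It is \emph{generic elliptic} if it is conjugate to an element whose powers are dense in $T$. Regular elliptic elements form an open set, in which generic elliptic elements have full measure.

\subsection{Adding a handle}
We construct $\Sigma_{h+1}$ from $\Sigma_h$ by attaching a tube whose two feet lie in a small disc around the base point. Let $b$ be the curve going around the tube. Let $a$ be the simple closed curve that runs once through the tube and closes up in the disc. Then
\[\Gamma_{h+1}/\langle\!\langle b\rangle\!\rangle=\Gamma_h*\langle a\rangle~.\]

\begin{defi}
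For $\tau:\Gamma_h\to G$ and $x\in G$, we denote by $\tau[x]$ the representation of $\Gamma_{h+1}$ that kills $b$, restricts to $\tau$ on the free factor $\Gamma_h$, and sends $a$ to $x$.
\end{defi}

Thus $\tau[1]$ is the pull-back of $\tau$ by the map that collapses the handle.

\begin{lem}\label{l:slide}
For every $\gamma\in\Gamma_h$, some simple closed curve $c_\gamma$ in $\Sigma_{h+1}$ has image $\gamma a$ in $\Gamma_h*\langle a\rangle$. If $\tau$ has dense image, all the representations $\tau[x]$, $x\in G$, have the same orbit closure.
\end{lem}

\begin{proof}
Push one foot of the tube around $\gamma$. The resulting diffeomorphism of $\Sigma_{h+1}$ preserves $b$. On $\Gamma_h*\langle a\rangle$, it fixes $\Gamma_h$ and sends $a$ to $\gamma a$. Take for $c_\gamma$ the image of the curve $a$. We also see that $\tau[x]$ and $\tau[\tau(\gamma)x]$ are in the same orbit, which gives the second claim.
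\end{proof}

\subsection{Orbit closures with non-empty interior}
Our goal is the following statement.

\begin{prop}\label{p:interior}
If $\tau:\Gamma_h\to G$ has dense image, then $\tau[1]$ lies in the interior of its orbit closure in $\X(\Sigma_{h+1},G)$.
\end{prop}

We first prove its infinitesimal version.

\begin{lem}\label{l:span}
Let $\tau$ have dense image and let $\rho=\tau[x]$. The tangent space at $\rho$ is spanned by the twists along $b$ and the twists along those $c_\gamma$ for which $\tau(\gamma)x$ is regular elliptic.
\end{lem}

\begin{proof}
Let $u$ be a cocycle whose class is symplectically orthogonal to all these twists. We must show that $u$ is a coboundary. Since $\rho(b)=1$, formula \eqref{e:twist} gives $u(b)=0$, so $u$ is a cocycle on $\Gamma_h*\langle a\rangle$. It defines a representation of this group over the dual numbers:
\[\widehat\rho(c)=\big(1+\varepsilon\ad u(c)\big)\Ad\rho(c)\in\End(\g_\C)\oplus\varepsilon\End(\g_\C)~,\qquad\varepsilon^2=0~.\]
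Let $A$ be the complex linear span of $\widehat\rho(\Gamma_h)$. For $M\in A$, let $\ell(M)$ be the coefficient of $\varepsilon$ in $\tr(M\widehat\rho(a))$.

Suppose that $\rho(\gamma a)$ is regular elliptic. By \eqref{e:twist}, $u(\gamma a)$ is orthogonal to the kernel of $1-\Ad\rho(\gamma a)$, so it lies in the image of this operator. Hence $\widehat\rho(\gamma a)$ is conjugate to $\Ad\rho(\gamma a)$, and $\ell(\widehat\rho(\gamma))=0$. This holds whenever $\tau(\gamma)$ belongs to a certain non-empty open subset of $G$.

For an open set $V\subset G$, let $A(V)$ be the span of the $\widehat\rho(\gamma)$ with $\tau(\gamma)\in V$. We claim that $A(V)=A$ as soon as $V\neq\emptyset$. Since $A$ is finite dimensional, $A(V)$ is the same space $A_0$ for all small enough neighborhoods $V$ of $1$. Taking $V'$ with $V'V'\subset V$, we see that $A_0$ is a subalgebra. As $G$ is connected and $\tau$ has dense image, $\tau^{-1}(V)$ generates $\Gamma_h$ as a semigroup. Thus $A_0=A$. For any non-empty open $V$, pick $\gamma_0\in\tau^{-1}(V)$; then $A(V)\supset\widehat\rho(\gamma_0)A_0=A$. This proves the claim, and shows that $\ell=0$.

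By Burnside's theorem, reduction modulo $\varepsilon$ maps $A$ onto $\End(\g_\C)$. Its kernel is a sub-bimodule of $\varepsilon\End(\g_\C)$, so it is zero or everything. The second case is impossible, because $\ell(\varepsilon M)=\tr(M\Ad x)$ would not vanish identically. Therefore $A$ is the graph of a derivation of $\End(\g_\C)$. This derivation is inner, which means that $\ad u$ is a coboundary on $\Gamma_h$ with values in $\End(\g_\C)$. The real $G$-module $\g$ is a direct summand of $\End(\g_\C)$, so $u$ is itself a coboundary on $\Gamma_h$.

After subtracting a coboundary, we may assume that $u=0$ on $\Gamma_h$. Then $A=\End(\g_\C)$, and $\ell=0$ reads
\[\tr\big(M\ad u(a)\Ad x\big)=0\quad\text{for all }M\in\End(\g_\C)~.\]
Hence $u(a)=0$, and $u=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:interior}]
Let $\mathcal C$ be the orbit closure of $\tau[1]$. Since $\Gamma_h$ is countable, we can choose $x$ so that every regular elliptic element of the form $\tau(\gamma)x$ is generic elliptic. It suffices to show that $\tau[x]$ is interior to $\mathcal C$. Indeed, the interior of $\mathcal C$ is invariant, and by Lemma~\ref{l:slide} it will then meet the orbit of $\tau[1]$.

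By Lemma~\ref{l:span}, there are simple closed curves $c_1,\ldots,c_k$, with generic elliptic images under $\tau[x]$, whose twists span the tangent space together with the twists along $b$. For $\rho$ close to $\tau[x]$, write $\rho(c_j)=h_jt_jh_j^{-1}$, where $h_j\in G$ and $t_j\in T$ depend analytically on $\rho$. For $\xi$ in the Lie algebra of $T$, let $\Phi_j(\xi,\rho)$ be the twist of $\rho$ along $c_j$ by $h_j\exp(\xi)h_j^{-1}$. Set
\[\Psi_0(x')=\tau[x']~,\qquad\Psi_j(x',\xi_1,\ldots,\xi_j)=\Phi_j\big(\xi_j,\Psi_{j-1}(x',\xi_1,\ldots,\xi_{j-1})\big)~,\]
where $x'$ and the $\xi_i$ range over small balls around $x$ and $0$.

We show by induction that $\Psi_j$ takes values in $\mathcal C$. For $j=0$ this is Lemma~\ref{l:slide}. For each non-trivial character $\chi$ of $T$, the analytic function $\chi\circ t_j\circ\Psi_{j-1}$ is different from $1$ at the center of its domain. By Baire's theorem, the powers of $t_j$ are therefore dense in $T$ for a dense set of parameters. For such parameters, every twist along $c_j$ by an element of $h_jTh_j^{-1}$ is a limit of Dehn twists of a point of $\mathcal C$. Since $\mathcal C$ is closed, it contains the whole image of $\Psi_j$.

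Finally, $\Psi_k$ is a submersion to $\X(\Sigma_{h+1},G)$ at $(x,0,\ldots,0)$, so its image contains a neighborhood of $\tau[x]$.
\end{proof}

\section{The size of the set of Hodge representations}\label{s:size}

\subsection{An upper bound}
Let $(X,\rho,f)$ be a triple as in Section~\ref{ss:vhs}, of depth $m$. We first compute the constraint on its deformations.

\begin{lem}\label{l:linear}
Let $(X_t,\rho_t,f_t)$ be a smooth path of such triples through $(X,\rho,f)$, and let $v\in H^1(\Sigma_g,\g_\rho)$ be the derivative of $\rho_t$ at $t=0$.
\begin{itemize}
\item If $m\geq2$, then $\ob(v)=0$.
\item If $m=1$, then $\ob(v)$ lies in the image of $\theta_*:H^1(X,T_X)\to H^1(X,E^{-1})$.
\end{itemize}
\end{lem}

\begin{proof}
We may identify the bundles $\g_{\rho_t}$ with a fixed smooth bundle of Lie algebras, in such a way that the grading of $E$ does not depend on $t$. The flat connections then read $\nabla_t=\nabla+t\ad\alpha+O(t^2)$, where $\alpha$ is a closed real form that represents $\pm v$.

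The differential $\theta_t$ of $f_t$ is the part of $\nabla_t$ that lowers the grading. By horizontality it takes values in $E^{-1}$, so $\alpha_p=0$ for $p\leq-2$. This proves the first claim.

If $J_t$ is the complex structure of $X_t$, holomorphicity reads $\theta_t\circ J_t=i\theta_t$. Differentiating gives
\[\alpha_{-1}\circ J-i\alpha_{-1}=-\theta\circ\dot J~.\]
Thus $\alpha_{-1}^{0,1}=\theta\circ\mu$ for some $(0,1)$-form $\mu$ with values in $T_X$, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:codim} $(i)$ and $(ii)$]
Fix a class $D$ of depth $m$. Let $\mathcal T$ be the Teichm\"uller space of $\Sigma_g$. The total spaces of the flat bundles $(\widetilde X\times\check D)/\Gamma_g$ form a proper holomorphic family over $\mathcal T\times\Hom(\Gamma_g,G_\C)$. Their holomorphic sections are parametrized by an open subset of the relative Douady space, which has countable topology \cite{Pourcin,Fujiki}.

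Horizontality of the section and reality of the representation are analytic conditions. Zariski density and the requirement that the section take values in $D$ are open conditions. Hence the triples $(X,\rho,f)$ form a real analytic space, which is a countable union of analytic manifolds. Subdividing these, we may assume that the map to $\X(\Sigma_g,G)$ has constant rank on each of them. It remains to bound this rank.

If $m\geq2$, the image of the differential lies in $\ker\ob$. By Lemma~\ref{l:ob} and the Riemann--Roch formula, this kernel has real codimension
\[2h^1(E^{-m})\geq2\big((g-1)\operatorname{rk}E^{-m}-\deg E^{-m}\big)\geq2g~.\]
There are countably many classes $D$, so $(i)$ follows.

If $m=1$, then $E^{-1}=f^*T_Y$ has rank $n$ and degree $-d$, and $d>0$ by Lemma~\ref{l:ob}. The image of the differential lies in $\ob^{-1}(\operatorname{im}\theta_*)$, whose real codimension is at least
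\[2\big(h^1(E^{-1})-h^1(T_X)\big)\geq2\big(n(g-1)+d-3(g-1)\big)~.\]
This proves $(ii)$.
\end{proof}

\subsection{Deforming a holomorphic curve}
Assume that $Y$ has an invariant complex structure. An equivariant holomorphic immersion $f:\widetilde X\to Y$ has a \emph{normal bundle} $N=f^*T_Y/T_X$, which is a holomorphic bundle on $X$.

\begin{prop}\label{p:deform}
Let $\rho\in\X(\Sigma_g,G)$ admit an equivariant holomorphic immersion with normal bundle $N$. Then the representations that admit an equivariant holomorphic immersion contain a submanifold of codimension $2h^1(N)$ through $\rho$. If $H^1(X,N)=0$, every representation close to $\rho$ admits one with the same vanishing property.
\end{prop}

\begin{proof}
Consider the equation $\bar\partial_Jf=0$. Here $J$ varies in a local slice for Teichm\"uller space, the flat connection varies in a local slice for $\X(\Sigma_g,G)$, and $f$ is a section of the associated bundle with fiber $Y$, of H\"older class $C^{1,1/2}$. As in Lemma~\ref{l:linear}, the linearized operator is, up to normalization,
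\[(\mu,\alpha,\xi)\longmapsto\bar\partial\xi+\alpha_{-1}^{0,1}-\theta\circ\mu~,\]
where $\xi$ is a section of $f^*T_Y$. This operator is Fredholm, and it is surjective because $\ob$ is. By the implicit function theorem, the solutions near $(X,\rho,f)$ form a manifold.

The tangent space of this manifold projects onto $\ob^{-1}(\operatorname{im}\theta_*)$. The cokernel of $\theta_*$ is $H^1(X,N)$, so this subspace has codimension $2h^1(N)$. Both claims follow, since being an immersion and the vanishing of $H^1(X,N)$ are open conditions.
\end{proof}

\subsection{Examples}

\begin{prop}\label{p:ball}
Let $n\geq2$ and $0<d<(n+1)(g-1)$. On every Riemann surface $X$ of genus $g$, some Zariski dense representation into $\PU(n,1)$ of degree $d$ admits an equivariant holomorphic immersion whose normal bundle satisfies
\[h^1(N)=\max\big(0,\ (n-3)(g-1)+d\big)~.\]
\end{prop}

\begin{proof}
Let $N$ be a general stable bundle of rank $n-1$ and degree $2g-2-d$. Then $h^0(N)=0$ or $h^1(N)=0$. Indeed, this holds for a sum of general line bundles whose degrees differ by at most one, and such a sum deforms to a stable bundle. By the Riemann--Roch formula, $h^1(N)$ has the required value. The slope $\nu$ of $N$ satisfies $\nu>1-g>\deg T_X$.

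We claim that the middle term of a general extension
\[0\longrightarrow T_X\overset{\theta}{\longrightarrow}W\longrightarrow N\longrightarrow0\]
is semistable. We let both $N$ and the extension class vary. Since $\Hom(N,T_X)$ has no sections, these extensions form a family over a smooth base. The first order deformations of $W$ in this family make up the image of $H^1(\Hom(N,W))$ in $H^1(\End W)$.

Suppose that the general $W$ is unstable, and let $M$ be its maximal destabilizing subbundle. On a dense open subset of the base, $M$ deforms along with $W$. Hence the map
\begin{equation}\label{e:HN}
H^1(\Hom(N,W))\longrightarrow H^1(\Hom(M,W/M))
\end{equation}
is zero. If $T_X\subset M$, then $M/T_X$ is zero or has slope at most $\nu$. As $\nu>\deg T_X$, the slope of $M$ would be smaller than that of $W$. So $T_X\not\subset M$, and $M\to N$ is injective as a map of sheaves. Then $\Hom(N,W)\to\Hom(M,W/M)$ is generically surjective, so \eqref{e:HN} is surjective. But $\Hom(M,W/M)$ has negative degree, so its $H^1$ is not zero. This contradiction proves the claim.

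We now check the hypothesis of Theorem~\ref{t:Simpson}. The bundle $\OO\oplus W$ has slope $-d/(n+1)$. Subbundles of $W$ have slope at most $-d/n$, which is smaller. If $T_X\subset W'\subsetneq W$ and $W'$ has rank $r+1$, then $0\leq r\leq n-2$ and $\deg W'\leq2-2g+r\nu$. The affine function
\[r\longmapsto2-2g+r\nu+(r+2)\frac{d}{n+1}\]
is negative at $r=0$ and vanishes at $r=n-1$. Thus $\OO\oplus W'$ also has slope smaller than $-d/(n+1)$. Theorem~\ref{t:Simpson} and the comment after it give the result.
\end{proof}

Theorem~\ref{t:codim} $(iii)$ follows from Propositions~\ref{p:deform} and~\ref{p:ball}.

\begin{proof}[Proof of Theorem~\ref{t:NL}]
Suppose that the Hodge representations have positive measure. By Theorem~\ref{t:codim}, $Y$ has an invariant complex structure, of dimension $n$, and $0<d\leq(3-n)(g-1)$ for some degree $d$ that occurs. Hence $n\leq2$, and $Y$ is the disc, the bidisc or $\B^2$. For the bidisc, each of the two factors contributes at least $1$ to the degree, so $g\geq3$.

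Conversely, for $\PSL(2,\R)$ the Fuchsian representations form an open set of Hodge representations. For $\PU(2,1)$, apply Theorem~\ref{t:codim} $(iii)$ with $d=1$.

For the bidisc and $g\geq3$, choose general effective divisors $Z_1$ and $Z_2$ of degree $2g-3$ on a Riemann surface $X$. By \cite{Troyanov}, $Z_i$ is the branching divisor of a conformal branched hyperbolic metric. Let $f_i$ be its developing map and $\rho_i$ its holonomy. Each $\rho_i$ has degree $1$, hence is Zariski dense in $\PSL(2,\R)$. If $(\rho_1,\rho_2)$ were not Zariski dense, an isometry of the disc would conjugate $\rho_1$ to $\rho_2$, by Goursat's lemma. Uniqueness of equivariant harmonic maps would then give $Z_1=Z_2$, which is false.

Since $Z_1$ and $Z_2$ are disjoint, $(f_1,f_2)$ is an immersion, with normal bundle $N=T_X(Z_1+Z_2)$. By Serre duality, $H^1(X,N)$ is dual to the space of holomorphic quadratic differentials vanishing on $Z_1+Z_2$. This space is zero, because $Z_1+Z_2$ consists of $4g-6\geq3g-3$ general points. We conclude with Proposition~\ref{p:deform}.
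\end{proof}

\section{Holomorphic curves in the complex hyperbolic plane}\label{s:curves}

In this section, $G=\PU(2,1)$.

\begin{defi}
A Zariski dense representation is \emph{unobstructed} if, for some complex structure $X$, it admits an equivariant holomorphic immersion $\widetilde X\to\B^2$ with $H^1(X,N)=0$.
\end{defi}

By Proposition~\ref{p:deform}, the unobstructed representations form an open set. This set is invariant under the mapping class group. Consequently,
\begin{equation}\label{e:closure}
\text{a representation is unobstructed as soon as its orbit closure contains one that is.}
\end{equation}

\subsection{Smoothing a node}

\begin{lem}\label{l:node}
If $\sigma:\Gamma_h\to G$ is unobstructed, then $\sigma[x]$ is unobstructed for some regular elliptic element $x$.
\end{lem}

\begin{proof}
Let $f:\widetilde X\to\B^2$ be the immersion. Choose a small disc $\Delta\subset\widetilde X$, centered at a lift $p_0$ of the base point, which embeds both in $X$ and in $\B^2$. Let $x_0$ be a regular elliptic element that fixes $f(p_0)$ and moves the tangent line of $f(\Delta)$ at this point. Then $f(\Delta)$ and $x_0f(\Delta)$ cross transversally at $f(p_0)$.

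Let $x$ be a conjugate of $x_0$, close to $x_0$, whose fixed point in $\B^2$ is not on $f(\Delta)$. The crossing persists: there are $p,q\in\Delta$ with $f(p)=xf(q)$, and the two branches are transverse. Moreover $p\neq q$, since $x$ does not fix $f(p)$.

The normal exponential map extends $f$ to an equivariant local diffeomorphism $\mathrm{dev}$, defined on the universal cover of a thin normal disc bundle $U_0\to X$. We give $U_0$ the pulled back complex structure. Choose disjoint closed discs $\Delta_p,\Delta_q\subset\Delta$ around $p$ and $q$ such that $f(\Delta_p)$ and $xf(\Delta_q)$ meet in one point. If $U_0$ is thin enough, $\mathrm{dev}$ and $x\circ\mathrm{dev}$ embed the tubes over $\Delta_p$ and $\Delta_q$ in $\B^2$, and their images overlap only near that point.

Gluing the two tubes along this overlap gives a complex surface $U$, locally modeled on $\B^2$. The image $C$ of $X$ in $U$ is a compact curve with one node. The holonomy of $U$ on $\pi_1(C)=\Gamma_h*\langle a\rangle$ is $\sigma$ on $\Gamma_h$, and sends $a$ to $x^{\pm1}$.

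Let $\pi:X\to C$ be the normalization. We have $\pi^*\OO_C(C)=N(p+q)$. Evaluation at the node thus gives an exact sequence
\[0\longrightarrow\pi_*N\longrightarrow\OO_C(C)\longrightarrow\C\longrightarrow0~.\]
Since $H^1(X,N)=0$, we get $H^1(\OO_C(C))=0$, and some section $s$ of $\OO_C(C)$ does not vanish at the node.

The obstructions to deforming a compact divisor lie in $H^1(\OO_C(C))$. This is a \v{C}ech computation with local equations of $C$; see \cite[Lectures 22--23]{Mumford}. The Douady space of $U$ is therefore smooth at $C$, and $s$ is tangent to a family of compact curves $C_t\subset U$. As $s$ does not vanish at the node, $C_t$ is smooth of genus $h+1$ for small $t\neq0$. By semicontinuity, its normal bundle has no $H^1$.

The inclusion of $C_t$ in $U$ is homotopic to the map $C_t\to C$ that collapses the vanishing cycle $b$. So the developing map of $U$ restricts to a holomorphic immersion of $\widetilde C_t$, equivariant under $\sigma[x^{\pm1}]$. Both $x$ and $x^{-1}$ are regular elliptic, and the lemma follows.
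\end{proof}

\subsection{Proof of Theorem~\ref{t:handles}}
The results of Section~\ref{s:handles} allow us to move along paths of dense representations.

\begin{lem}\label{l:path}
Let $(\tau_t)_{0\leq t\leq1}$ be a continuous path of representations of a closed surface group into $G$, all with dense image. If $\tau_1[x]$ is unobstructed for some $x\in G$, then $\tau_0[1]$ is unobstructed.
\end{lem}

\begin{proof}
Let $I$ be the set of $t$ such that $\tau_t[1]$ is unobstructed. It is open, and it contains $1$ by Lemma~\ref{l:slide} and \eqref{e:closure}. Suppose that $t\notin I$. By \eqref{e:closure}, the orbit closure of $\tau_t[1]$ contains no unobstructed representation. By Proposition~\ref{p:interior}, it contains $\tau_{t'}[1]$ for all $t'$ close to $t$. So the complement of $I$ is open, and $I=[0,1]$.
\end{proof}

Let $\rho$, $d$ and $g'$ be as in Theorem~\ref{t:handles}, and set $h=g'-2$. Let $\sigma_0:\Gamma_h\to G$ be obtained from $\rho$ by adding $h-g$ trivial handles. We will show that $\sigma_0[1][1]$ is unobstructed.

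Since $0<d\leq h-1$, Proposition~\ref{p:ball} provides an unobstructed representation $\sigma_1:\Gamma_h\to G$ of degree $d$. By Theorem~\ref{t:Xia}, there is a path $(\sigma_t)$ from $\sigma_0$ to $\sigma_1$ in $\Hom(\Gamma_h,G)$. This space is semialgebraic, so we may choose a semialgebraic path. The $\sigma_t$ need not have dense image, and we use one handle to correct this.

No $\sigma_t$ is trivial, because $d\neq0$. The fixed set of $\sigma_t(\Gamma_h)$ in $\C\mathbf P^2$ thus has real dimension at most $2$. The union $Z$ of these fixed sets is semialgebraic of dimension at most $3$, so it has measure zero. By Lemma~\ref{l:node}, the regular elliptic elements $y$ such that $\sigma_1[y]$ is unobstructed form a non-empty open set. We pick in it a generic elliptic element $y$ whose three fixed points in $\C\mathbf P^2$ lie outside $Z$.

We claim that every $\sigma_t[y]$ has dense image. Let $H$ be the closure of this image. It contains the maximal torus topologically generated by $y$. Its Lie algebra is therefore the sum of the Lie algebra of this torus and some of the three real root planes.
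\begin{itemize}
\item If there is no root plane, $H$ normalizes the torus. It then fixes the unique fixed point of $y$ in $\B^2$.
\item If there is exactly one, the identity component of $H$ has a unique fixed point in $\C\mathbf P^2$. This is a fixed point of $y$, and it is fixed by $H$.
\end{itemize}
Both cases are excluded by the choice of $y$. Any two root planes generate $\g$, so $H=G$.

Finally, $\sigma_0$ has dense image. A path from $1$ to $y$ in $G$ thus joins $\sigma_0[1]$ to $\sigma_0[y]$ through dense representations. Following it by the path $(\sigma_t[y])$, we join $\sigma_0[1]$ to $\sigma_1[y]$ through dense representations of $\Gamma_{h+1}$. By Lemma~\ref{l:node}, $\sigma_1[y][x]$ is unobstructed for some $x$. By Lemma~\ref{l:path}, so is $\sigma_0[1][1]=\rho\circ p_*$. This proves Theorem~\ref{t:handles}.\qed

\section{More Hodge representations}\label{s:more}

\subsection{Homology classes of dense subgroups}
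Let $\Lambda$ be a subgroup of $\PU(2,1)$, viewed as an abstract group. The canonical bundle of $\B^2$ defines a class $\kappa\in H^2(\Lambda,\Z)$. If $\Lambda$ is a torsion-free cocompact lattice, the class of a holomorphic curve must be of type $(1,1)$. For dense subgroups, there is no such constraint.

\begin{coro}\label{c:homology}
Let $\Lambda$ be a finitely generated dense subgroup of $\PU(2,1)$, and let $A\in H_2(\Lambda,\Z)$. The following are equivalent:
\begin{itemize}
\item $\kappa(A)>0$;
\item there exist a closed Riemann surface $X$, a surjection $\rho:\pi_1(X)\to\Lambda$ with $\rho_*[X]=A$, and a $\rho$-equivariant holomorphic map $\widetilde X\to\B^2$.
\end{itemize}
\end{coro}

\begin{proof}
Such a holomorphic map is not constant, since $\Lambda$ has no fixed point. The canonical bundle of $\B^2$ has positive curvature, so $\kappa(A)>0$.

Conversely, every class in $H_2(\Lambda,\Z)$ is the image of the fundamental class under some $\rho:\Gamma_g\to\Lambda$. Replacing $\rho$ by $\rho[x]$ with $x\in\Lambda$ does not change this class. Doing so for a finite set of generators, we may assume that $\rho$ is surjective. Its degree is $\kappa(A)$, and Theorem~\ref{t:handles} applies.
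\end{proof}

\subsection{Density}
The classical Noether--Lefschetz locus has measure zero but is dense. A local version of this phenomenon occurs here for all Hermitian groups.

\begin{prop}
Let $G$ be simple and of Hermitian type. For all large $g$, the Hodge representations are dense in a non-empty open subset of $\X(\Sigma_g,G)$.
\end{prop}

\begin{proof}
Let $\Lambda$ be a torsion-free irreducible cocompact lattice in $G\times G$ \cite[\S18.7]{WM}. Its projection to the first factor is dense. By the Lefschetz hyperplane theorem, the projective manifold $\Lambda\backslash(Y\times Y)$ contains a smooth curve $X_0$ whose fundamental group surjects onto $\Lambda$. The first projection gives a Hodge representation of $\pi_1(X_0)$ with dense image.

Let $g_0$ be the genus of $X_0$. Take a double cover of $X_0$ branched at $2k\geq4$ points of a small disc. It has genus $2g_0-1+k$, and the pulled back representation is Hodge and has dense image. The preimage of the disc has genus $k-1\geq1$, and the representation is trivial on it. Up to the mapping class group, the pulled back representation is therefore of the form $\tau[1]$, where $\tau$ has dense image. Its orbit consists of Hodge representations, and we conclude by Proposition~\ref{p:interior}.
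\end{proof}

\end{document}
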